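\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\begin{center}
\textbf{SELF-SIMILAR TOPOLOGICAL TRANSITIONS IN MEAN CURVATURE MOTION OF SURFACE CLUSTERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct self-shrinking solutions of mean curvature motion for
clusters of surfaces in $\mathbb{R}^3$ with triple junctions and
quadruple points. They describe the disappearance of a tetrahedral,
cubic or dodecahedral grain, and the collapse of a triangular, square
or pentagonal face. The triangular collapse is continued past the
singular time by a self-expander, in which a junction segment has
replaced the face. Thus two basic topological transitions of
three-dimensional grain growth are realized by exact solutions,
regular at all times but one.
\end{abstract}

\vspace{.5cm}

\textbf{0. Introduction: Topological transitions in clusters.}\vspace{.2cm}

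In the standard model of grain growth, the surfaces separating the
grains move by mean curvature and obey Plateau's laws: they meet in
threes along curves, and the curves meet in fours at points. From time
to time the combinatorial type of the cluster changes. Two of the
basic changes, which simulations build in by hand (see \cite{Lazar}),
are the following. A tetrahedral grain shrinks and leaves a single
quadruple point; or a triangular face shrinks and gives way to a
junction curve transversal to it. In this paper we construct
solutions which go through each of these events.\vspace{.2cm}

For networks of curves, self-shrinking regions can be found by ODE
methods; see \cite{LensSeminar} for the lens and \cite{Networks} for
a survey. For surfaces, short-time existence with triple junctions was
proved for graphs in \cite{Freire1}, and more generally in \cite{DGK}
and \cite{SchulzeWhite}; these results exclude quadruple points.
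Global weak solutions are constructed in \cite{KimTonegawa}, and
self-expanders with quadruple points are studied in \cite{Liao}. On
singularities little is known. The closest earlier result is
\cite{BHM}, where an ODE shooting argument produces a rotationally
symmetric self-shrinking lens. To our knowledge, no self-shrinker with
a quadruple point has been constructed before, apart from the static
tetrahedral cone. Such a cluster has no continuous symmetry, so one
has to solve a partial differential equation on a domain with
corners.\vspace{.2cm}

As in \cite{Freire2}, reflections reduce the problem to one surface
with prescribed contact angles. The walls now form a polyhedral cone,
and we obtain the shrinkers as blow-up limits of the flow. The
argument rests on two facts. First, the unit normal is trapped in a
spherical triangle with no obtuse angle; this gives a gradient bound
which persists up to the singular time. Second, any minimal surface
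with the same contact angles is unstable. This forces the collapse to
occur at the parabolic rate, so that the collapsing grain or face
survives in the limit.\vspace{.2cm}

We turn to the statements. A \emph{regular cluster} is a finite union
of embedded surfaces (\emph{sheets}) with the following structure.
Away from a finite set, the sheets are smooth up to their boundaries,
and meet in threes along smooth curves at angles $2\pi/3$. At each
point of the finite set (a \emph{quadruple point}) six sheets of class
$C^{1+\alpha}$ meet, and the tangent cone is the cone over the edges
of a regular tetrahedron. A regular cluster $\Sigma$ is a
\emph{shrinker} if $H=\frac12 x\cdot\nu$ on every sheet, and an
\emph{expander} if $H=-\frac12 x\cdot\nu$. Then $\sqrt{-t}\,\Sigma$,
respectively $\sqrt t\,\Sigma$, moves by mean curvature.\vspace{.2cm}

\textbf{Theorem 1.} \emph{For $k=3,4,5$ there exist shrinkers $G_k$
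and $F_k$ in $\mathbb{R}^3$ as follows.}

\emph{(1) $G_k$ has the symmetries of the regular tetrahedron, cube or
dodecahedron, respectively. It consists of the boundary of a bounded
star-shaped grain, with the combinatorial type of that solid, and of
the part outside the grain of the cone over the edges of the solid.}

\emph{(2) $F_k$ has the symmetries of a regular $k$-gonal prism. It
consists of a bounded flat face in $\{z=0\}$ with $k$ sides and $k$
quadruple points, $2k$ unbounded curved sheets, and $k$ unbounded flat
vertical sheets.}

\emph{In each case the mean curvature of the curved sheets is nowhere
zero.}\vspace{.2cm}

As $t\uparrow0$, $\sqrt{-t}\,G_3$ converges to the tetrahedral cone,
which is a static regular cluster. This gives the first transition.
The next theorem gives the second.\vspace{.2cm}

\textbf{Theorem 2.} \emph{There is an expander $E$ such that
$$\lim_{t\uparrow0}\sqrt{-t}\,F_3=\lim_{t\downarrow0}\sqrt t\,E,$$
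the convergence being locally uniform, and smooth away from the origin.
The cluster $E$ has no sheet in $\{z=0\}$. It has exactly two
quadruple points, joined by a junction segment along the $z$-axis.}
\vspace{.2cm}

These singularities form out of an infinite-dimensional class of
symmetric, mean convex initial data, which we call \emph{admissible}
and define in 1.3.\vspace{.2cm}

\textbf{Theorem 3.} \emph{An admissible cluster evolves by mean
curvature through regular clusters on an interval $(0,T)$, $T<\infty$.
(In the case of a face the motion takes place in the slab $|z|\le1$,
with a prescribed angle on its boundary.) The diameter of the grain,
or of the face, is bounded above and below by positive multiples of
$\sqrt{T-t}$. Every sequence $t_j\uparrow T$ has a subsequence along
which the clusters, dilated by $(T-t_j)^{-1/2}$, converge to a
shrinker as in Theorem 1.}\vspace{.3cm}

\emph{Notation.} For a surface with unit normal $\nu$ we set $A=d\nu$
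and $H=\mathrm{tr}A$, so the normal velocity is $-H$. The outer unit
conormal is $\mu$. The subscript $t$ on a set denotes the time. The
constants $c,C>0$ and $\alpha\in(0,1)$ may change from line to line.
\vspace{.3cm}

\emph{Remarks.}

(1) We prove neither uniqueness of the shrinkers nor stability under
perturbations which break the symmetry. In particular we do not claim
that every tetrahedral grain or triangular face disappears in this way.
Grains and faces with two sides are not treated.\vspace{.2cm}

(2) Several tools are borrowed. Invariant convex sets for parabolic
systems go back to \cite{Weinberger}. The speed is estimated by the
device of \cite{Tso}, in the capillary form used in \cite{MWW}. The
function $\ell$ defined below serves as a test function for capillary
stability in \cite{HongSaturnino}. Regularity of capillary graphs at a
corner is due to \cite{Simon} and \cite{Lieberman1}. We need a version
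which is uniform under rounding of the corner, and prove it by
hole-filling from an identity in \cite[Ch.~3]{Grisvard}.\vspace{.3cm}

\emph{Outline.} Section 1: We reduce the problem to one surface and
introduce the triangle of normals. Section 2: We prove two lemmas, on
invariant regions and on corners. Section 3: We construct the flow,
as a limit of flows in domains with rounded edges. Section 4: We
determine the rate of collapse. Section 5: We blow up, and obtain
Theorems 1 and 3. Section 6: We prove Theorem 2.

\vspace{.5cm}\textbf{1. Reduction to one surface.}\vspace{.2cm}

\textbf{1.1. The two domains.} Fix $k\in\{3,4,5\}$ and let
$s_k=\sin(\pi/k)$. We treat two cases together.\vspace{.2cm}

\emph{Case (G).} Take the regular solid centered at the origin with
$k$-gonal faces, three at each vertex. Let $P$ be the cone over one
face. Its $k$ walls meet at angles $2\pi/3$. Its axis, with unit
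direction $d$, makes an angle $\gamma$ with the walls, where
$\cos\gamma=1/(2s_k)$. We put $r=|x|$ and
$$p=-\frac{d}{2\sin\gamma}.$$

\emph{Case (F).} In cylindrical coordinates $(r,\phi,z)$, let
$P=\{|\phi|\le\pi/k,\ 0\le z\le1\}$, and let $P_\infty$ be the same
set without the restriction $z\le1$. We put
$$p=-\frac{e_1}{2s_k}+\frac{e_3}2.$$

In both cases $|p|<1$ is equivalent to $s_k^2>1/3$, which holds for
$k\le5$. We consider surfaces $M\subset P$ given as graphs: $r$ is a
positive function of $x/|x|$ in case (G), and of $(\phi,z)$ in case
(F). Let $K\subset P$ be the region on the side of smaller $r$, and
let $\nu$ point out of $K$. Define
$$\xi=\nu+p,\qquad \ell=\xi\cdot\nu=1+p\cdot\nu\ge1-|p|>0.$$
On a wall with inner unit normal $n$ we impose
$$\xi\cdot n=0.\eqno(BC)$$
The contact angle $\theta$, measured inside $K$, then satisfies
$\cos\theta=-p\cdot n$. It is $2\pi/3$ on the floor $\{z=0\}$ in case
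(F), and $\pi/3$ on all other walls. The points where $M$ meets an
edge of $P$ are its \emph{corners}. We always assume that $M$ is
\emph{symmetric}: invariant under the dihedral group of $P$ in case
(G), and under $\phi\mapsto-\phi$ in case (F).\vspace{.2cm}

Such a surface unfolds to a cluster. In case (G), take the images under
the symmetries of the solid of $M$ and of the walls outside $K$. In
case (F), take the images under the symmetries of the prism of $M$,
of the two vertical walls outside $K$, and of $K\cap\{z=0\}$. By $(BC)$
all angles along junction curves are $2\pi/3$. Each corner (except
those on $\{z=1\}$) becomes a quadruple point. The added sheets lie in
planes through the origin, so $H=x\cdot\nu=0$ on them. It therefore
suffices to study $M$.\vspace{.3cm}

\textbf{1.2. The triangle of normals.} Let $P'$ be a fundamental
domain for the symmetries of $P$ just listed. We attach to it three
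planes $\Pi_i$ through the origin, with unit normals $n_i$, and three
numbers $\beta_i$.

In case (G), $\Pi_1$ contains a wall, $\Pi_2$ is the mirror through an
edge of that wall, and $\Pi_3$ is the mirror perpendicular to it. The
$n_i$ point into $P'$, and $\beta=(\frac12,0,0)$.

In case (F), $P'=P\cap\{\phi\ge0\}$. The planes $\Pi_1,\Pi_2,\Pi_3$
contain $\{\phi=\pi/k\}$, $\{z=0\}$, $\{\phi=0\}$, respectively. The
vectors $n_1,n_3$ point into $P'$, while $n_2=-e_3$. Here
$\beta=(\frac12,\frac12,0)$.

In both cases
$$p\cdot n_i=-\beta_i\le0,\qquad n_i\cdot n_j\le0\quad(i\ne j).$$
By $(BC)$ and symmetry, $\nu$ belongs to the circle
$C_i=\{\nu\in S^2;\ \nu\cdot n_i=\beta_i\}$ along $M\cap P'\cap\Pi_i$.
In case (F) we also have $\nu\in C_2$ on $\{z=1\}$. Let
$${\cal C}=\{x;\ x\cdot n_i\ge0,\ i=1,2,3\},\qquad
{\cal G}=\{\nu\in S^2;\ \nu+p\in{\cal C}\},$$
and let $e_{ij}$ be the unit vector along the edge $\Pi_i\cap\Pi_j$ of
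$\cal C$. Since $|p|<1$ and $\beta_i\ge0$, the set
${\cal G}=\{\nu\cdot n_i\ge\beta_i\}$ is a geodesically convex triangle
with sides on the $C_i$. At its vertex $\nu_{ij}$, the vector $\xi$ is
a positive multiple of $e_{ij}$. The interior angle $\alpha_{ij}$
there satisfies
$$\cos\alpha_{ij}=\frac{\beta_i\beta_j-n_i\cdot n_j}
{\sqrt{(1-\beta_i^2)(1-\beta_j^2)}}\ge0.$$
So $\cal G$ has two acute angles and one right angle. The right angle
is at $\nu_*:=\nu_{13}$ in case (G), and at $\nu_*:=\nu_{23}$ in case
(F). At $\nu_*$ the great circle $C_3$ meets a small circle.

Any two vectors in $\cal C$ have nonnegative inner product, and
$-p\cdot e>0$ for $0\ne e\in\cal C$ by inspection. Writing $\nu=\xi-p$
we obtain
$$\nu\cdot e\ge c|e|\quad\mbox{for }\nu\in{\cal G},\ e\in{\cal C}.\eqno(1.1)$$

We call $M$ \emph{confined} if $\nu\in\cal G$ on $M\cap P'$. Let $x_*$
be the point of $M$ on $\Pi_1\cap\Pi_3$ in case (G), and on
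$\Pi_2\cap\Pi_3$ in case (F). It is the midpoint of a junction curve,
and $\nu(x_*)=\nu_*$. We measure the size of the grain or face by
$\delta=|x_*|$. By (1.1), a confined surface satisfies
$$\begin{array}{lll}
\mbox{(G):}&|\nabla\log r|\le C,& c\delta\le r\le C\delta;\\[2pt]
\mbox{(F):}&|\partial_\phi\log r|\le C,\quad \frac12\le\partial_zr\le C,&
c(\delta+z)\le r\le C(\delta+z).
\end{array}\eqno(1.2)$$\vspace{.1cm}

\textbf{1.3. Admissible data.} A surface $M_0$, or its cluster, is
\emph{admissible} if it is symmetric, confined and of class $C^{1,1}$,
satisfies $(BC)$ and $H\ge0$, and is planar near each corner. Such
surfaces exist.

In case (F), let $K_0$ be the set of $x\in P$ with $x\cdot\nu\le1$ for
all $\nu$ in ${\cal G}\cap C_2$ and in its mirror image. Then $M_0$ is
a piece of the circular cone $\sqrt3\,r=2+z$, continued on each side by
a tangent plane. These planes have normal $\nu_{12}$ and its mirror
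image, so $M_0$ is admissible.

In case (G), let $v_1,\dots,v_k$ be the images of $\nu_{12}$ under the
symmetries of $P$, and set
$$K'=\{x\in P;\ x\cdot v_j\le1\ \forall j\},\quad
B=\{x\in P;\ |x-p|\le1\},\quad K_0=K'+B.$$
Consider a point where the sphere $|x-p|=1$ meets a wall with inner
normal $n$. The normal $\nu$ of the sphere there is a nonnegative
combination of $-n$ and the two $v_j$ belonging to that wall. Hence
$x\cdot\nu$ attains its maximum over $K'$ on that wall. It follows that
an outer normal of $B$ at this point, other than $\nu$, supports $K_0$
only at points of $\partial P$. So every point of $M_0$ has the form
$x'+\xi$, where $x'\in K'$, $\xi=\nu+p\in P$, and $\nu$ is the normal
of $M_0$. Thus $M_0$ lies in the boundary of the unit neighborhood of
$K'+p$, and is convex and $C^{1,1}$. The point $x'+\xi$ lies on a wall
only if $\xi$ does, which gives $(BC)$. Convexity and symmetry give
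$\nu\cdot n_2,\ \nu\cdot n_3\ge0$ on $P'$, so $M_0$ is confined. Near
a corner, $M_0$ is a translate of a face of $K'$.\vspace{.3cm}

\textbf{1.4. Basic formulas.} For a surface moving by mean curvature,
let ${\cal J}=\partial_t-\Delta-|A|^2$, with $\partial_t$ the normal
time derivative. For any constant vector $v$,
$${\cal J}H=0,\qquad{\cal J}(\nu\cdot v)=0,\qquad{\cal J}\ell=-|A|^2.\eqno(1.3)$$
Suppose $(BC)$ holds on a smooth convex wall, with second fundamental
form $I\!I\ge0$. A variation with normal component $f$ may be
represented by the field $f\xi/\ell$, which is tangent to the wall. The
normal then varies by $-\nabla f+(f/\ell)\nabla\ell$. Since
$n=\cos\theta\,\nu-\sin\theta\,\mu$, the linearization of $(BC)$ is
$$\nabla_\mu(f/\ell)=q\,f/\ell,\qquad
q=\frac{I\!I(\xi,\xi)}{\ell\sin\theta}\ge0.\eqno(1.4)$$
This holds for $f=H$, and for $f=\nu\cdot v$ if translation by $v$
preserves the wall locally. On flat walls, and on mirrors, $q=0$.

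In graph coordinates the flow is a quasilinear equation with an oblique
boundary condition, uniformly parabolic when the gradient is bounded.
We use the classical theory of such problems on smooth domains
\cite{Lieberman2}. It provides short-time existence, and continuation
while the gradient stays bounded. It also provides \emph{local
estimates}: bounds on a solution and its gradient give bounds on all
derivatives, up to smooth parts of the boundary, on smaller parabolic
cylinders. Nothing about corners is quoted.

\vspace{.5cm}\textbf{2. Invariant regions and corners.}\vspace{.2cm}

\textbf{2.1. Enlarging the triangle.} For $i\ne j$, let $w_{ij}$ be the
unit tangent to $C_i$ at $\nu_{ij}$ which points away from $\cal G$.
Since $\cal G$ is convex and has no obtuse angle,
$$\nu\cdot w_{ij}\le0\quad\mbox{on }{\cal G}.$$
Equality holds only at $\nu_{ij}$, with one exception: one of the two
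vectors at $\nu_*$ is $-n_3$, and for it equality holds along the side
${\cal G}\cap C_3$. Given $\epsilon>0$, put
$\epsilon_{ij}=\epsilon^{1/2}$ if $\nu_{ij}=\nu_*$, and
$\epsilon_{ij}=\epsilon$ otherwise. Let
$v_{ij}=w_{ij}-\epsilon_{ij}e_{ij}$; note that $v_{ij}\perp n_i$. Define
$${\cal R}_\epsilon=\{\nu\in S^2;\
\nu\cdot(n_i+\epsilon^{1/3}e_{12})\ge\beta_i,\ \
\nu\cdot v_{ij}\le0\ \mbox{ for all }i\mbox{ and all }j\ne i\}.$$
By (1.1), all these inequalities are strict on $\cal G$. Also
${\cal R}_\epsilon\to\cal G$ as $\epsilon\to0$.\vspace{.2cm}

\textbf{Lemma 2.1.} \emph{Let $\epsilon$ be small. If
$\nu\in C_i\cap\partial{\cal R}_\epsilon$, then $\nu\cdot v_{ij}=0$ for
some $j$.}\vspace{.2cm}

\emph{Proof.} The point $\nu$ is near $\cal G$ but not in it. So it
lies on $C_i$ at a small distance $s>0$ beyond a vertex $\nu_{ij}$.
From $\nu\cdot v_{ij}\le0$ we get
$$s\le(1+o(1))\,\epsilon_{ij}\,\nu_{ij}\cdot e_{ij}.$$
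We check that all the other inequalities are strict at $\nu$. For those
involving $\epsilon^{1/3}$, this follows from $s=O(\epsilon^{1/2})$.
For $v_{ji}$, it follows from
$\nu\cdot w_{ji}=s\cos\alpha_{ij}+O(s^2)$ and $\cos\alpha_{ij}<1$. A
vector $w$ belonging to another vertex satisfies $\nu_{ij}\cdot w<0$,
except in the exceptional case above. In that case $\nu_{ij}$ is acute,
so $s=O(\epsilon)$, whereas the inequality has been relaxed by a
multiple of $\epsilon^{1/2}$. \hfill$\Box$\vspace{.3cm}

\textbf{2.2. The estimate at a corner.} Let $\Omega_0\subset\mathbb{R}^2$
be a sector of opening less than $\pi$. Let $\Omega_1\subset\Omega_0$ be
a smooth convex domain which agrees with $\Omega_0$ outside the unit
disk $B_1$, and let $\Omega_\kappa=\kappa\Omega_1$ for $\kappa>0$. For a
graph over $\Omega_\kappa$, denote by $Y$ the horizontal part of $\xi$.
\vspace{.2cm}

\textbf{Lemma 2.2.} \emph{Let $0\le\kappa\le1/8$. Let $u$ be smooth on
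$\bar\Omega_\kappa\cap B_1$, except at the vertex if $\kappa=0$. Assume
that $|Du|,|H|\le\Lambda$, and that the graph satisfies $(BC)$ on
$\partial\Omega_\kappa\times\mathbb{R}$. Then on
$\Omega_\kappa\cap B_{1/4}$ we have
$$|Y(x)|\le C(|x|+\kappa)^\alpha,\qquad [Du]^{(\alpha)}\le C,$$
with $C$ and $\alpha$ independent of $\kappa$.}\vspace{.2cm}

\emph{Proof.} Orient the graph upwards, and let $W=\sqrt{1+|Du|^2}$.
Then $Y$ is a constant vector minus $Du/W$. So $\mathrm{div}\,Y=H$, and
$DY=-aD^2u$ with $a$ symmetric and uniformly positive. In particular
$\mathrm{tr}(DY\,DY)\ge c|DY|^2$. We have
$$\mathrm{div}\big(Y\,\mathrm{div}\,Y-(Y\cdot D)Y\big)=H^2-\mathrm{tr}(DY\,DY).$$
Since $Y$ is tangent to the boundary, the outward flux of the field on
the left is $I\!I(Y,Y)\ge0$. Multiplying by $\eta^2$ and integrating,
$$\int\eta^2|DY|^2\le C\int\eta^2+C\int|D\eta|^2|Y|^2\eqno(2.1)$$
for any Lipschitz $\eta$ supported in $B_1$. If $\kappa=0$ we first take
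$\eta$ vanishing near the vertex, and then remove this restriction by
a logarithmic cutoff, using that $Y$ is bounded.

Let $e(s)=\int_{\Omega_\kappa\cap B_s}|DY|^2$. By (2.1), $e(1/2)\le C$.
On each straight side one component of $Y$ vanishes, and these two
components are independent. So for $s\ge\kappa$ the Poincar\'e
inequality $\int|Y|^2\le Cs^2\int|DY|^2$ holds on
$\Omega_\kappa\cap(B_{2s}\setminus B_s)$ and on
$\Omega_\kappa\cap B_{2s}$. Then (2.1) gives
$$e(s)\le Cs^2+C\big(e(2s)-e(s)\big).$$
Adding $Ce(s)$ to both sides and iterating, we find
$e(s)\le Cs^{2\alpha}$ for $\kappa\le s\le1/2$. Hence the mean of
$|Y|^2$ over $\Omega_\kappa\cap B_{2s}$ is at most $Cs^{2\alpha}$.

Near $x$, at the scale $s=\max\{|x|,\kappa\}$, the boundary is
uniformly smooth. The H\"older gradient estimate for conormal problems
with bounded right-hand side \cite[Ch.~10]{LU} gives
$[Y]^{(\alpha')}\le Cs^{-\alpha'}$ there. Interpolating with the bound
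for the mean gives both assertions, with a smaller $\alpha$.
\hfill$\Box$

\vspace{.5cm}\textbf{3. Existence of the flow.}\vspace{.2cm}

\textbf{Proposition 3.1.} \emph{Let $M_0$ be admissible. There are
$T\in(0,\infty]$ and a mean curvature motion $M_t$, $0\le t<T$,
starting at $M_0$, by symmetric confined surfaces satisfying $(BC)$.
For $t>0$ it is smooth, with $H>0$, away from the corners. On each
interval $[0,T']$, $T'<T$, the function $H$ and the $C^{1+\alpha}$ norm
of $M_t$ are bounded. If $T<\infty$, then $\delta(t)\to0$ as $t\to T$.}
\vspace{.2cm}

\emph{Proof. Step 1: Rounding.} Let $P^\kappa$ be obtained from $P$ by
rounding, symmetrically and at scale $\kappa$, the edges met by $M_0$.
Away from the apex or axis, $P^\kappa$ is a cylinder over
$\Omega_\kappa$ near each such edge. Impose $(BC)$ on all of
$\partial P^\kappa$. Near a corner of $M_0$, $\xi$ is parallel to the
edge, so $M_0\cap P^\kappa$ satisfies $(BC)$ for small $\kappa$.

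Choose a smooth symmetric vector field $V$, homogeneous of degree zero,
which is tangent to the walls, constant near each of these edges, and
has values in ${\cal C}\setminus\{0\}$ on $P'$. To get one, interpolate
between $\partial_r$ and the direction of the edge by a cutoff in the
angular variables. Write the moving surface as a graph along the flow
lines of $V$. We obtain a classical problem on a fixed smooth domain.
It has a unique, hence symmetric, solution $M^\kappa_t$ for short time,
smooth for $t>0$ and with $\nu$ continuous up to $t=0$.

Fix $\delta_0>0$, $T_0<\infty$ and a small $\epsilon$. Let
$[0,T^\kappa)\subset[0,T_0)$ be the maximal interval on which the
solution exists, $\delta>\delta_0$, and $\nu$ lies in the interior of
${\cal R}_\epsilon$ on $P'$. On this interval $V\cdot\nu\ge c$, by
(1.1). So the gradient is bounded, and the solution extends smoothly to
time $T^\kappa$. The constants in the next two steps depend on $M_0$,
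$\delta_0$ and $T_0$, but not on $\kappa$.\vspace{.2cm}

\emph{Step 2: The speed.} The surface $M_0$ is an outer barrier, as
$H\ge0$ on it. For $\Lambda$ large and $t$ small, the surfaces
$\{x-\Lambda t\,\xi(x);\ x\in M_0\}$ satisfy $(BC)$ and are inner
barriers. The maximum principle, applied to difference quotients in
$t$, then gives $H\ge0$ for all $t$, and
$\limsup_{t\to0}\sup H\le C$.

On a flat wall, (1.4) gives
$\nabla_\mu(V\cdot\nu/\ell)=\nu\cdot D_\mu V/\ell$. This is bounded, and
vanishes near the edges. Let $\zeta$ be a smooth function which
vanishes near the edges, and near each wall is minus the distance to
the wall times a cutoff. We arrange that $\nabla_\mu\zeta\ge0$ on the
boundary, and $\nabla_\mu\zeta\ge c$ at boundary points where
$DV\ne0$. Put
$$J=e^{\Lambda\zeta}\,V\cdot\nu-\epsilon_0\ell,$$
with $\Lambda$ large and then $\epsilon_0$ small. Then $c\le J\le C$,
and $\nabla_\mu(J/\ell)\ge qJ/\ell$ on the whole boundary. By (1.3),
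$${\cal J}J\ge\epsilon_0|A|^2-C|A|-C\ge-C.$$
Thus $\nabla_\mu(H/J)\le0$ on the boundary, and
$$(\partial_t-\Delta-2\nabla\log J\cdot\nabla)(H/J)\le C\,H/J.$$
We conclude that $0\le H\le C$ on $(0,T^\kappa]$.\vspace{.2cm}

\emph{Step 3: The normal stays inside ${\cal R}_\epsilon$.} Near a
rounded edge, $M_t^\kappa$ is a Lipschitz graph in the direction of the
edge. By Step 2 and Lemma 2.2, $|\nu-\nu_{12}|\le C\kappa^\alpha$ on the
rounded part of the boundary in $P'$. For small $\kappa$, $\nu$ is
therefore interior to ${\cal R}_\epsilon$ there. The same is true at
points lying on two faces of $P'$, where $\nu$ is a vertex of $\cal G$.

Suppose that $\nu(x)\in\partial{\cal R}_\epsilon$ at time $T^\kappa$,
for some $x\in P'$. Each inequality defining ${\cal R}_\epsilon$ has the
form $g:=\beta-\nu\cdot v\le0$ with $\beta\ge0$. So
${\cal J}g=-\beta|A|^2\le0$, and $g<0$ at earlier times. If $x$ is
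interior to $P'$, one such $g$ vanishes at $x$, contradicting the strong
maximum principle. Otherwise $x$ lies on exactly one flat face, and
$\nu(x)\in C_i$ for the corresponding $i$. By Lemma 2.1 we may take
$g=\nu\cdot v_{ij}$. As $v_{ij}\perp n_i$, (1.4) gives
$\nabla_\mu(g/\ell)=0$, contradicting the Hopf lemma. Hence either
$T^\kappa=T_0$ or $\delta(T^\kappa)=\delta_0$.\vspace{.2cm}

\emph{Step 4: The limit.} Let $\kappa\to0$, and take a diagonal
sequence with $\epsilon,\delta_0\to0$ and $T_0\to\infty$. Step 2, Lemma
2.2 and the local estimates give a limit flow with the stated
regularity. It is confined, since ${\cal R}_\epsilon\to\cal G$, and it
exists as long as $\delta>0$. It has $H\ge0$. If $H$ vanished at a
positive time away from the corners, the strong maximum principle and
the Hopf lemma would show that $M_0$ is minimal. Being planar near a
corner, $M_0$ would then be planar, contrary to
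$\nu_*\ne\nu_{12}$. \hfill$\Box$

\vspace{.5cm}\textbf{4. The rate of collapse.}\vspace{.2cm}

The function $\delta$ is decreasing. The point $x_*$ moves along a fixed
ray and has a fixed normal, so
$$-\delta'(t)=c_*H(x_*,t)\eqno(4.1)$$
for a constant $c_*>0$.\vspace{.2cm}

\textbf{Lemma 4.1.} \emph{For $0\le s\le t<T$ we have
$\delta(s)\le C\big(\delta(t)+\sqrt{t-s}\big)$.}\vspace{.2cm}

\emph{Proof.} By (1.2), for small $\eta$ the interior of $K_s$ contains
a ball of radius $\eta\delta(s)$, disjoint from the walls, whose center
has $r\ge c\delta(s)$. Here $c$ is independent of $\eta$, and in case (F)
we take the center at height $2\eta\delta(s)$. By comparison with a
shrinking sphere, the center lies in $K_t$ as long as
$t-s<\eta^2\delta(s)^2/4$. For such $t$, (1.2) gives
$\delta(t)\ge c\delta(s)$, if $\eta$ is small enough. For all other $t$
we have $\delta(s)\le C\sqrt{t-s}$. \hfill$\Box$\vspace{.2cm}

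The next result is what prevents the blow-up limit from being a static
cone.\vspace{.2cm}

\textbf{Proposition 4.2.} \emph{We have $T<\infty$, and
$c(T-t)\le\delta(t)^2\le C(T-t)$.}\vspace{.2cm}

\emph{Proof.} Fix $t_0\in(0,T)$ and let $\Theta(t)=\delta(t)H(x_*,t)>0$.
We claim that $\Theta\ge c$ on $[t_0,T)$. By (4.1) this gives
$(\delta^2)'\le-c$, hence $T<\infty$ and the lower bound. The upper bound
then follows from Lemma 4.1, on letting $t\to T$.

If the claim fails, there are times $t_j\to T$ with
$$\Theta_j:=\Theta(t_j)=\min_{[t_0,t_j]}\Theta\to0.$$
Move $t_j$ to time $0$ and rescale parabolically so that $\delta(0)=1$.
Either $t_j\to\infty$ or $\delta(t_j)\to0$, so the rescaled time
intervals exhaust $(-\infty,0]$. On them $1\le\delta(t)\le
C(1+\sqrt{|t|})$, by Lemma 4.1. By (1.2) and the local estimates, a
subsequence of the flows converges for $t\le0$, locally uniformly, and
smoothly away from the corners. The limit domain is $P$ in case (G). In
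case (F) it is $P_\infty$ or a dilate of $P$.

Away from the corners, the mean curvatures $H_j$ are positive solutions
of ${\cal J}H_j=0$, $\nabla_\mu(H_j/\ell)=0$, with locally uniformly
smooth coefficients. Also $H_j(x_*,0)=\Theta_j$. By the parabolic
Harnack inequality, which holds up to the smooth boundary,
$H_j/\Theta_j$ is locally bounded for $t<0$. Hence the limit flow is a
static minimal surface $N$ satisfying $(BC)$. Along a further
subsequence, $H_j/(\ell\Theta_j)$ converges to a solution $w\ge0$ on
$N\times(-\infty,0)$ of
$$\partial_tw=\ell^{-2}\,\mathrm{div}(\ell^2\nabla w)+\frac{|A|^2}{\ell}\,w,
\qquad\nabla_\mu w=0.$$
Here we used $\Delta\ell+|A|^2\ell=|A|^2$ on $N$. By the choice of $t_j$,
we have $w(x_*,t)\ge c$ for all $t<0$. The Harnack inequality then
bounds $w$ from below on any compact set avoiding the corners, by a
positive constant independent of $t<0$.

Let $\eta$ be a Lipschitz function on $N$ with compact support avoiding
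the corners. Integrating by parts,
\begin{align*}
\frac d{dt}\int_N\eta^2\ell^2\log w
&=\int_N\ell^2\big(\eta^2|\nabla\log w|^2-2\eta\nabla\eta\cdot\nabla\log w\big)
+\int_N|A|^2\ell\eta^2\\
&\ge\int_N|A|^2\ell\eta^2-\int_N\ell^2|\nabla\eta|^2 .
\end{align*}
The surface $N$ is not planar: its normal is $\nu_*$ at $x_*$, while on
one face of $P'$ it lies on the circle $C_i$ which does not contain
$\nu_*$. By (1.2), $N$ is Lipschitz at the corners and has quadratic
area growth. Logarithmic cutoffs at the corners and at infinity
therefore give an $\eta$ for which the last line is a positive
constant. Then $\int\eta^2\ell^2\log w\to-\infty$ as $t\to-\infty$. This
contradicts the lower bound for $w$. \hfill$\Box$

\vspace{.5cm}\textbf{5. The blow-up.}\vspace{.2cm}

We now prove Theorems 1 and 3. Let $\tau=-\log(T-t)$ and
$\tilde M_\tau=e^{\tau/2}M_t$. These surfaces move with normal velocity
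$$v=\tfrac12\,x\cdot\nu-H,$$
and $c\le\tilde\delta(\tau)\le C$ by Proposition 4.2.

We use the monotonicity formula of \cite{Huisken}, with wall terms
added. Let $f=\chi^2e^{-|x|^2/4}$. In case (G), $\chi=1$. In case (F),
$\chi=\chi_0(e^{-\tau/2}z)$, where $\chi_0$ is a cutoff equal to $1$ on
$[0,\frac13]$ and to $0$ on $[\frac23,\infty)$. Set
$${\cal E}(\tau)=\int_{\tilde M_\tau}f
-\sum_{\rm walls}\cos\theta\int_{\tilde K_\tau\cap\,{\rm wall}}f .$$
By (1.2), $\cal E$ is bounded. The walls on which $f\ne0$ are invariant
under dilations. Along such a wall, $\partial\tilde M_\tau$ advances
with conormal speed $v\cot\theta$, and the boundary of
$\tilde K_\tau\cap{\rm wall}$ with speed $v/\sin\theta$. So the
boundary terms in the first variation cancel. The corners contribute
nothing, since the surfaces are $C^1$ and $H$ and $v$ are bounded. The
derivatives of $\chi$ are supported in $\{|x|\ge e^{\tau/2}/3\}$. Hence
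$${\cal E}'(\tau)\le\int_{\tilde M_\tau}v\,(fH+Df\cdot\nu)+Ce^{-\tau}
\le-\frac12\int_{\tilde M_\tau}v^2f+Ce^{-\tau},$$
and so $\int^\infty\!\!\int v^2f\,d\tau<\infty$.

Let $\tau_j\to\infty$. By (1.2) and the local estimates, a subsequence
of the flows $\tilde M_{\tau_j+\tau}$, $|\tau|\le1$, converges locally
uniformly, and smoothly away from the corners. The limit has $v=0$. It
is thus a fixed symmetric confined surface $\Sigma$, in $P$ for (G) and
in $P_\infty$ for (F), which satisfies $(BC)$ and
$$H=\tfrac12\,x\cdot\nu,\qquad c\le\delta\le C.$$
In particular $H$ is locally bounded. By Lemma 2.2 with $\kappa=0$,
$\Sigma$ is $C^{1+\alpha}$ at the corners.

We have $H\ge0$, and $H=\frac12x\cdot\nu>0$ at $x_*$ and at the corners
by (1.1). The strong maximum principle and the Hopf lemma, applied to
$\sqrt{-t}\,\Sigma$, give $H>0$ everywhere. Unfolding $\Sigma$ as in 1.1
gives $G_k$ or $F_k$. Together with Propositions 3.1 and 4.2, this
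proves Theorem 3. Since admissible data exist, it also proves Theorem 1.
\hfill$\Box$

\vspace{.5cm}\textbf{6. From a face to an edge.}\vspace{.2cm}

It remains to prove Theorem 2. Let $k=3$, and let $\Sigma$ be the surface
just obtained in case (F). From now on $x=(x_1,x_2)$ denotes a point of
the sector $S=\{|\phi|\le\pi/3\}\subset\mathbb{R}^2$. For a graph
$z=u(x,t)$ with $K$ above it, $\nu=(Du,-1)/W$, where
$W=\sqrt{1+|Du|^2}$. The flow and $(BC)$ on the vertical walls become
$$\partial_tu=W\,\mathrm{div}\frac{Du}W,\qquad
\Big(\frac{Du}W-\frac{e_1}{\sqrt3}\Big)\cdot n=0.\eqno(6.1)$$
The plane $\lambda(x)=x_1/\sqrt2$ is a static solution.\vspace{.3cm}

\textbf{6.1. The cone at time zero.} Since $\nu\cdot e_3\le-\frac12$, the
surface $\sqrt{-t}\,\Sigma$ is the graph of a function $u(\cdot,t)$ with
$|Du|\le\sqrt3$, defined on the part of $S$ outside the triangular
face. Extend $u$ by zero. As $H>0$, $u$ increases as $t\uparrow0$ to a
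Lipschitz function $u_0$, homogeneous of degree one.

For $x_2\ge0$, confinement gives $\nu\cdot e_2\ge0$ and
$\nu\cdot n_1\ge\frac12$, whence $\nu\cdot e_1\ge1/\sqrt3$. So
$\partial_2u\ge0$ and $\partial_1u\ge1/\sqrt2$ on the graph, and
therefore $u_0\ge\lambda$. In particular $u_0>0$ for $x\ne0$, and there
the convergence is smooth by the local estimates. By the strong
maximum principle, $H>0$ persists at $t=0$. Thus
$$u_0\ge\lambda,\qquad u_0\not\equiv\lambda.\eqno(6.2)$$\vspace{.1cm}

\textbf{6.2. The forward solution.} Approximate $S$ by bounded smooth
convex domains $S_j$ which agree, in the disk $B_j$, with $S$ rounded
at scale $1/j$. Choose smooth, uniformly Lipschitz functions on $S_j$
which converge locally uniformly to $u_0$ and satisfy the boundary
condition in (6.1) on all of $\partial S_j$. This can be arranged by
changing the normal derivative in a thin boundary layer. Solve (6.1) on
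$S_j$ with these data.

The function $h=-\nu\cdot e_3/\ell>0$ satisfies, by (1.3) and (1.4),
$$(\partial_t-\Delta-2\nabla\log\ell\cdot\nabla)h=\frac{|A|^2}\ell\,h\ge0,
\qquad\nabla_\mu h=qh\ge0.$$
So $\min h$ is nondecreasing. The gradients are uniformly bounded, and
the solutions exist for all $t>0$. Let $J=-\nu\cdot e_3-\epsilon_0\ell$,
with $\epsilon_0$ so small that $J\ge c$. Then
${\cal J}J=\epsilon_0|A|^2$ and $\nabla_\mu(J/\ell)\ge qJ/\ell$. As
$|A|^2\ge H^2/2$, the maximum principle gives $\Phi'\le-c\Phi^3$ for
$\Phi=\max|H|/J$. Hence $|H|\le C/\sqrt t$, uniformly in $j$.

A subsequence converges to a solution $u$ of (6.1) on
$S\times(0,\infty)$, smooth for $x\ne0$, with
$$|Du|\le C,\qquad|\partial_tu|\le C/\sqrt t,\qquad u(\cdot,0)=u_0.\eqno(6.3)$$
By Lemma 2.2, $|Du-D\lambda|\le C|x|^\alpha$ near the vertex. The local
estimates give $|D^3u|\le C|x|^{-2}$ there. By interpolation, for some
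$\sigma\in(0,1)$,
$$|Du-D\lambda|\le C|x|^\sigma,\qquad|D^2u|\le C(1+|x|^{\sigma-1}),\eqno(6.4)$$
locally uniformly in $t>0$.\vspace{.2cm}

\textbf{Lemma 6.1.} \emph{Let $u,\tilde u$ solve (6.1) on
$S\times(0,\infty)$, and satisfy (6.4) and the two bounds in (6.3). If
$u\le\tilde u$ at $t=0$, then $u\le\tilde u$ for all $t$.}\vspace{.2cm}

\emph{Proof.} Fix $0<t_0<t_1$. On $[t_0,t_1]$ the function
$g=u-\tilde u$ is bounded above and solves
$$\partial_tg=a^{ij}\partial^2_{ij}g+b\cdot Dg,\qquad m\cdot Dg=0
\mbox{ on the sides of }S.$$
Here $a$ is uniformly elliptic, $|b|\le C(1+|x|^{\sigma-1})$, and $m$ is
bounded and uniformly oblique, pointing outwards. At the vertex $Dg=0$.
Also $m$ tends there to $-a_0n$, where $a_0$ is the derivative of the
map $Du\mapsto Du/W$ at $D\lambda$. This matrix is diagonal and
positive, and $n\cdot e_1>0$, so $m\cdot e_1\le-c$ near the vertex. Let
$$\Psi=-x_1-\Lambda|x|^{1+\sigma}\quad\mbox{for }|x|\le s.$$
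Taking $\Lambda$ large and then $s$ small, we have for $0<|x|\le s$
$$a^{ij}\partial^2_{ij}\Psi+b\cdot D\Psi\le-1,\qquad
m\cdot D\Psi>0\mbox{ on the sides}.\eqno(6.5)$$
Extend $\Psi$ to $S$, with bounded first and second derivatives for
$|x|\ge s$, so that $\Psi\to\infty$ at infinity and $m\cdot D\Psi>0$ on
both sides. The last condition is met by making the normal derivative
large.

For $C$ large and any $\epsilon>0$, the function
$g-\epsilon(\Psi+Ct)$ attains its maximum over $S\times[t_0,t_1]$. For
$t>t_0$ this cannot happen in the interior or on the sides. Nor can it
happen at the vertex, where the derivative in the direction $e_1$ is
$\epsilon$. Letting $\epsilon\to0$, we get
$\sup g\le\sup g(\cdot,t_0)\le C\sqrt{t_0}$, where the last constant
comes from (6.3). Now let $t_0\to0$. \hfill$\Box$\vspace{.3cm}

\textbf{6.3. Conclusion.} By Lemma 6.1 the solution with initial value
$u_0$ is unique in this class. So it is even in $x_2$, and invariant
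under parabolic scaling:
$$u(x,t)=\sqrt t\,U(x/\sqrt t).$$
By (6.2) and Lemma 6.1, $g:=U-\lambda$ is nonnegative and not
identically zero. It satisfies
$$a^{ij}\partial^2_{ij}g+\tfrac12x\cdot Dg=\tfrac12g,\qquad m\cdot Dg=0,$$
so $g>0$ for $x\ne0$, by the strong maximum principle and the Hopf lemma.

Suppose $g(0)=0$. Take $\Psi$ as in (6.5), with $b=x/2$ and $s$ small.
For small $\epsilon$, the function $g+\epsilon\Psi$ is positive on
$\{|x|=s\}$ and zero at the vertex. Its minimum over $S\cap\bar B_s$ is
therefore nonpositive. As before, it is attained neither on the sides
nor at the vertex. At an interior minimum we have
$g\le-\epsilon\Psi\le C\epsilon s$, and so
$$0\le(a^{ij}\partial^2_{ij}+\tfrac12x\cdot D)(g+\epsilon\Psi)
\le\tfrac12C\epsilon s-\epsilon<0.$$
This contradiction shows $U(0)>0$. Hence $U>0$ on all of $S$.

Let $E$ consist of the graphs of $\pm U$ over $S$ and their rotations
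by $\pm2\pi/3$, together with the regions $\{|z|\le U\}$ in the three
half-planes $\phi=\pm\pi/3,\ \pi$. By (6.1) and Lemma 2.2, $E$ is a
regular cluster and an expander. Its three flat sheets meet along the
segment $\{x=0,\ |z|\le U(0)\}$, whose endpoints are the only quadruple
points. Finally, $\sqrt t\,E$ and $\sqrt{-t}\,F_3$ both converge, as
$t\to0$, to the cone obtained in the same way from $u_0$. Away from the
origin the convergence is smooth, by the local estimates, since $u_0$
is smooth there and satisfies the boundary condition. This proves
Theorem 2. \hfill$\Box$

\newpage

\end{document}
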